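# The Chow ring of a classifying space need not be finitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we show that there is a finite $p$-group $G$ such that $CH^i(BG)/p$ is infinite over $\mathbb C$ for all large $i$. This answers a question of Totaro. The Evens–Venkov finiteness theorem for group cohomology therefore has no analogue for Chow rings.

## 1. Introduction

For a linear algebraic group $G$, Totaro [T1] defined $CH^iBG=CH^i(U/G)$. Here $U$ is an open subset of a representation, $G$ acts freely on $U$, and the complement of $U$ has codimension greater than $i$. Pandharipande [P] computed this ring algebraically for $O(m)$ and $SO(2m+1)$, and deduced a finite presentation of the Chow ring of the Hilbert scheme of rational normal curves. Many further cases have since been computed; see [T2]. The basic general question is whether $CH^*BG$ is always finitely generated, as $H^*(BG,\mathbb Z)$ is.

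The best previous results are Totaro's.

* The ring $CH^*BG$ is generated in bounded degree [T1], [T2, Theorem 5.1]. So it is finitely generated if and only if every group $CH^iBG$ is. The groups $CH^1BG$ and $CH^2BG$ are generated by Chern classes.
* For some finite groups, $CH^i(BG_F)/p$ is infinite over a suitable infinitely generated field $F$ that is not algebraically closed [T3]. Those cycles are created by enlarging the base field. By rigidity, no extension of algebraically closed fields of characteristic zero creates such cycles.

Totaro asked whether $CH^iBG$ is finitely generated for finite $G$ over an algebraically closed field [T3, §3]. The finite generation problem is still recorded as open in [Z]. We answer it in the negative.

**Theorem.** *For every prime $p$ there is a finite $p$-group $G$ of nilpotency class two such that, over every algebraically closed field of characteristic zero, $CH^i(BG)/p$ is infinite for all sufficiently large $i$.*

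**Corollary.** *For this group, over $\mathbb C$:*

1. *The ring $CH^*BG$ is not noetherian.*
2. *For every embedding $G\subset GL_m$, the homogeneous space $GL_m/G$ has a Chow group that is not finitely generated.*
3. *For large $i$, the map $CH^iBG\to H^{2i}(BG,\mathbb Z)$ has infinite kernel, and Totaro's map $CH^iBG\to(MU^*BG\otimes_{MU^*}\mathbb Z)^{2i}$ is not an isomorphism.*

Totaro [T1] conjectured that the last map is an isomorphism when $MU^*BG$ is concentrated in even degrees. We do not decide whether our group satisfies that hypothesis. The group is also not explicit, because one step of the proof uses compactness.

### Outline

Smooth projective varieties with infinite Chow groups modulo $p$ were found by Schoen [Sn]; see also [T4], [Sc]. Those works rest on a $p$-adic vanishing theorem of Bloch and Esnault [BE]. Their examples involve abelian threefolds, whereas the varieties approximating $BG$ are unirational. We connect the two through Brauer classes.

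In §§2–3 we show that certain Brauer classes are pulled back from varieties built out of quotients of representations, in a way that preserves a $p$-adic smallness condition. In §4 this condition gives a vanishing theorem in the spirit of [BE], with no assumption of good reduction. In §§5–6 we construct a correspondence from the cube of an elliptic curve, and cycles on that cube with nonzero Abel–Jacobi invariant. In §7 the vanishing theorem shows that the resulting cycles span an infinite group.

### Conventions

Fix $p$ and put $n=p^{31}$. Fix compatible $p$-power roots of unity in $\overline{\mathbb Q}$. Cohomology is étale with coefficients in $\mathbb Z/n$ unless indicated otherwise. Base fields contain $\mu_n$, and Tate twists are omitted. We write $\beta$ for the Bockstein of $\mathbb Z/n\to\mathbb Z/n^2\to\mathbb Z/n$.

For a field $L\supset\overline{\mathbb Q}$ we write $(x)\in H^1(L)$ for the Kummer class, and $(x,y)=(x)\cup(y)$. By Merkurjev–Suslin [MS], $H^2(L,\mathbb Z/m)=K_2(L)/m=\mathrm{Br}(L)[m]$ for $m$ a power of $p$.

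*Rigidity* means that Chow groups modulo $m$ are unchanged under extension of algebraically closed fields of characteristic zero [L].

## 2. Homomorphisms satisfying the Steinberg relation

Let $K\supset\overline{\mathbb Q}$ be a field. Valuation rings of $K$ are arbitrary and need not contain $\mathbb Q$.

* Call $g\in K^*$ **flat** if $g\in R^*K^{*n}$ for every valuation ring $R$ of $K$.
* Call $f\in K^*$ **étale** if, for every such $R$, we have $f\in uK^{*n}$ for some $u\in R^*$ with $du\in n\Omega_{R/\mathbb Z}$.

**Proposition 2.1.** *Let $f$ be étale and $g$ flat. Let $O$ be a valuation ring of characteristic zero, and let $\theta:K^*\to O^2$ be a homomorphism with $\theta(x)\wedge\theta(1-x)=0$ for all $x\ne0,1$. Then $\theta(f)\wedge\theta(g)\in nO$.*

This is modelled on the theory of commuting pairs of Bogomolov and Tschinkel [BT]. Case 1 below is the rigid element argument of [AEJ]. In Case 2, $\theta$ turns out to be a logarithmic derivative.

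*Proof.* Put $\Lambda=\operatorname{Frac}O$ and $T=\ker\theta$, so that $-1\in T$. If $\theta(x)\neq\theta(y)$, then $x+y\ne0$ and
$$\theta(x+y)=s\,\theta(x)+(1-s)\,\theta(y)\tag{1}$$
for a unique $s\in\Lambda$, depending only on $x/y$. Set $\varphi(x/y)=s/(1-s)$. This defines $\varphi:K^*\setminus T\to\Lambda\cup\{\infty\}$, with $\varphi(1/x)=1/\varphi(x)$. Call $x\notin T$ *flexible* if $\varphi(x)\neq0,\infty$.

**Case 1: the images of all flexible elements lie in a line through $0$.** Let $H\subset K^*$ be the preimage of that line. The group $K^*/H$ is torsion-free, and $1+x\in T\cup xT$ for $x\notin H$. Put
$$\mathfrak n=\{x\in K^*\setminus H:1+x\in T\}.$$
For $x\notin H$, exactly one of $x,1/x$ lies in $\mathfrak n$. For $x,y\in\mathfrak n$ we have three facts.

(i) *$-x\in\mathfrak n$.* Otherwise $\theta(1-x^2)=\theta(x)$, whereas $\theta(1-x^2)\in\{0,2\theta(x)\}$.

(ii) *$x(1+y)^{\pm1}\in\mathfrak n$.* Suppose $w=1+x(1+y)$ has $\theta(w)=\theta(x)$. From $w=(1+x)(1+y)-y$ we get $\theta(x)=\theta(y)$. Then $xy\notin H$, and $w=(1+x)+xy$ gives $\theta(w)\in\{0,2\theta(x)\}$, a contradiction. For the other sign, note that $(1+y)^{-1}\in1+\mathfrak n$.

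(iii) *If $xy\notin H$, then $xy\in\mathfrak n$.* Indeed $1-xy=(1+x)\bigl(1-x\frac{1+y}{1+x}\bigr)\in T$.

Put $R=\{0\}\cup\mathfrak n\cup\{h\in H:h\mathfrak n\subset\mathfrak n\}$. For $h\in H$, one of $h,1/h$ lies in $R$. Otherwise there are $x,y\in\mathfrak n$ such that $x'=1/(hx)$ and $y'=h/y$ lie in $\mathfrak n$. One of $xy,xy'$ is outside $H$. Since $xx'yy'=1$, fact (iii) puts both that element and its inverse in $\mathfrak n$, which is impossible.

The set $R$ is closed under products. The only case left to check is $x,y\in\mathfrak n$ with $xy\in H$. Then $1/(xy)\notin R$ because $x/(xy)\notin\mathfrak n$, so $xy\in R$.

Also $1+R\subset R$. For elements of $\mathfrak n$ this is (ii). Let $h\in R\cap H$ with $h\ne-1$. If $1+h\notin H$, then $1-(1+h)\in H$ forces $-(1+h)\in\mathfrak n$. If $1+h\in H$, then for $x\in\mathfrak n$,
$$1+(1+h)x=(1+x)\Bigl(1+\frac{hx}{1+x}\Bigr)\in T.$$

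Thus $R$ is a valuation ring of $K$ with $R^*\subset H$. Modulo $n$-th powers, $f$ and $g$ lie in $R^*$, and the conclusion follows.

**Case 2: there are two flexible elements with independent images.** We first show that if $\theta(x),\theta(y)$ are independent and $\varphi(x),\varphi(y)$ are finite, then
$$\varphi(x+y)=\varphi(x)+\varphi(y),\qquad\varphi(xy)=\varphi(x)\varphi(y).\tag{2}$$

Suppose $\theta(x_1),\theta(x_2),\theta(x_3)$ are not collinear. Then $x_1+x_2+x_3\ne0$. Let $(\alpha_1,\alpha_2,\alpha_3)$ be the barycentric coordinates of $\theta(x_1+x_2+x_3)$. This point lies on the line joining $\theta(x_1+x_2)$ to $\theta(x_3)$. Hence $\varphi((x_1+x_2)/x_3)=(\alpha_1+\alpha_2)/\alpha_3$, and $\varphi(x_1/x_2)=\alpha_1/\alpha_2$ unless $\alpha_1=\alpha_2=0$. The same holds after permuting indices. Applying this to $(x,y,1)$ and $(xy,y,1)$ gives $\alpha_3\neq0$ in both cases, and proves (2).

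Using inverses, we obtain
$$\varphi(xz)=\varphi(x)\varphi(z)\qquad(z\text{ flexible})\tag{3}$$
whenever $\theta(x),\theta(z)$ are independent, even if $\varphi(x)=\infty$. If they are dependent and $x,xz\notin T$, choose a flexible $z'$ with image independent of $\theta(z)$. Computing $\varphi(xzz')$ in two ways proves (3) again.

For $u\in T$ put $\varphi(u)=\varphi(uz)/\varphi(z)$, with $z$ flexible. Two choices $z,z'$ with independent images give the same value, by (3) applied to the flexible element $z'/z$. Any other two choices can be compared with a third. Now (3) and $\varphi(1/x)=1/\varphi(x)$ hold for all $x\in K^*$.

Put $\varphi(0)=0$ and $R_0=\{x:\varphi(x)\neq\infty\}$. Note that $\pm1\in R_0$. Multiplying $x$ and $y$ by flexible elements if necessary, we can make their images independent. So (2) and (3) show that $R_0$ is closed under products and that $\varphi$ is multiplicative on $R_0$.

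Put $\Phi(x)=\varphi(x)(1,\theta(x))\in\Lambda^3$ and $\Phi(0)=0$. We claim that for nonzero $x,y\in R_0$,
$$x+y\in R_0,\qquad\Phi(x+y)=\Phi(x)+\Phi(y).$$

Suppose first that $\theta(x)\ne\theta(y)$. Multiplying both by the same flexible element if necessary makes their images independent. Then (2) gives the first coordinate of the claim, and (1) together with multiplicativity gives the other two.

Suppose next that $\theta(x)=\theta(y)$. Choose a flexible $z$ with $\theta(z)\ne\theta(x)$, and with $\theta(z)\neq\theta(x+y)$ if $x+y\ne0$. Since $\varphi(x/z)\neq\infty$, we have $\theta(x+z)\ne\theta(y)$. So $x+y+z\in R_0$ and
$$\Phi(x+y+z)=\Phi(x)+\Phi(y)+\Phi(z).$$
This settles the case $x+y=0$. If $x+y\notin R_0$, then $\theta(x+y+z)=\theta(x+y)\ne\theta(-z)$, and the first case gives $x+y\in R_0$, a contradiction. Hence $x+y\in R_0$ and $\Phi(x+y+z)=\Phi(x+y)+\Phi(z)$. The claim follows.

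Thus $\varphi:R_0\to\Lambda$ is a place of $K$, and $R=\varphi^{-1}(O)$ is a valuation ring of $K$. The map $D(x)=\varphi(x)\theta(x)$ is a derivation $R\to O^2$, where $R$ acts through $\varphi$. Write $f=uh^n$ with $u\in R^*$ and $du\in n\Omega_{R/\mathbb Z}$. Then $\theta(u)=D(u)/\varphi(u)\in nO^2$, so $\theta(f)\in nO^2$. ∎

**Corollary 2.2.** *Let $f$ be étale and $g$ flat. There are elements $t_1,\dots,t_r\in K^*$, vectors $\xi_j,\eta_j\in\mathbb Z^r$ for $0\le j\le J$, and a power $N\ge n$ of $p$ with the following properties.*

(a) *Up to factors in $\overline{\mathbb Q}^*$, we have $t^{\xi_0}=f$ and $t^{\eta_0}=g$. For $j\geq1$, up to such factors, $t^{\xi_j}=x_j$ and $t^{\eta_j}=1-x_j$ for some $x_j\in K$.*

(b) *Let $O$ be a valuation ring of characteristic zero with $p\notin O^*$, and let $\theta:\mathbb Z^r\to O^2$ be a homomorphism. If $\theta\xi_j\wedge\theta\eta_j\in NO$ for all $j\ge1$, then $\theta\xi_0\wedge\theta\eta_0\in nO$.*

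*Proof.* For a finite set $\Sigma\subset K\setminus\{0,1\}$, consider the subgroup of $K^*/\overline{\mathbb Q}^*$ generated by $f$, $g$, and all $x,1-x$ with $x\in\Sigma$. It is free abelian, and a basis gives data as in (a).

Suppose (b) fails for every pair $(\Sigma,N)$. Take an ultraproduct of counterexamples, for an ultrafilter containing all tails of this directed set. We obtain a valuation ring $O'$ in which $p$ is a nonzero nonunit, and a homomorphism $\theta:K^*\to O'^2$. All $\theta(x)\wedge\theta(1-x)$ lie in the prime ideal $\mathfrak q=\bigcap_m p^mO'$, while $\theta(f)\wedge\theta(g)\notin nO'$. This contradicts Proposition 2.1 for the characteristic zero valuation ring $O'/\mathfrak q$. ∎

## 3. Brauer classes on compactified linear quotients

In this section varieties are over $\overline{\mathbb Q}$. A **linear quotient** is a variety $U/\Gamma$ such that:

* $\Gamma$ is a linear algebraic group, $\Gamma^\circ$ is a central torus, and $\Gamma/\Gamma^\circ$ is abelian;
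* $U$ is an invariant open subset of a representation, and $U\to U/\Gamma$ is a $\Gamma$-torsor.

A variety is **linearly stratified** if it is a finite disjoint union of locally closed linear quotients. This property is preserved by products.

**Lemma 3.1.** *If $Z$ is linearly stratified and $CH_*(Z)/p$ is infinite, then $CH^i(BG)/p$ is infinite for some $i$ and some finite $p$-group $G$ of class at most two.*

*Proof.* By the localization sequence, some stratum $U/\Gamma$ has infinite Chow groups modulo $p$. Since $CH^*B\Gamma\to CH^*(U/\Gamma)$ is onto, some $CH^i(B\Gamma)/p$ is infinite.

Lift generators of $\Gamma/\Gamma^\circ$ to elements of finite order. Since $\Gamma$ is nilpotent of class at most two, they generate a finite subgroup $\Gamma_1$. It is normal, and $\Gamma/\Gamma_1$ is a torus. Hence $CH^*B\Gamma_1$ is the quotient of $CH^*B\Gamma$ by finitely many elements of degree one. If all $CH^i(B\Gamma_1)/p$ were finite, induction on $i$ would give the same for $\Gamma$. Finally, restriction from $\Gamma_1$ to its Sylow $p$-subgroup is injective modulo $p$, by transfer. ∎

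Let $O$ be a valuation ring of a field $L\supset\overline{\mathbb Q}$. Let $M_O\subset\Omega_{L/\mathbb Q}$ be the $O$-span of the forms $\operatorname{dlog}x$, $x\in L^*$. Its finitely generated submodules are free, so $\bigwedge^2M_O\subset\Omega^2_{L/\mathbb Q}$. We obtain a map
$$\operatorname{dlog}:H^2(L)=K_2(L)/n\longrightarrow\textstyle\bigl(\bigwedge^2M_O\bigr)/n.$$
Call a class $B\in H^2(Y)$ **small** if $\operatorname{dlog}(y^*B)=0$ for all such $L$ and $O$ with $p\notin O^*$, and all $y\in Y(L)$. The definition makes sense for any $\overline{\mathbb Q}$-scheme $Y$, and pullbacks of small classes are small.

**Proposition 3.2.** *Let $f\in K^*$ be étale and $g\in K^*$ flat. There are a linearly stratified smooth projective variety $Y$, a small class $B\in H^2(Y)$, and a point $y\in Y(K)$ with $y^*B=(f,g)$.*

The construction follows the pattern of the unramified Brauer classes of Saltman [Sa] and Bogomolov [Bo].

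*Proof.* **Step 1: the variety.** Take the data of Corollary 2.2. Let $\mu_N^r$ act on $\mathbb P(V_0)=\mathbb P^r$ by scaling the affine coordinates. For $j\ge1$, let it act on $\mathbb P(V_j)=\mathbb P^{N-1}$ through
$$(\xi_j,\eta_j):\mu_N^r\to\mu_N^2\subset PGL_N,$$
where $\mu_N^2$ is generated by a cyclic shift and $\operatorname{diag}(1,\zeta_N,\dots,\zeta_N^{N-1})$. Put
$$Y_0=\Bigl(\prod_{j=0}^J\mathbb P(V_j)\Bigr)/\mu_N^r.$$
Let $Y\to Y_0$ be its functorial resolution. This resolution is projective, is an isomorphism over the smooth locus, commutes with smooth morphisms, and is equivariant for algebraic group actions [K, 3.36 and 3.9.1].

Over the torus $\mathbb G_m^r/\mu_N^r\cong\mathbb G_m^r$, with coordinates $\mathsf t_i$, lies a smooth open subset $Y^\circ\subset Y$. It is the fibre product of the Severi–Brauer schemes of the degree $N$ symbol algebras $(\mathsf t^{\xi_j},\mathsf t^{\eta_j})_N$, $j\geq1$. So a point $t\in(L^*)^r$ lifts to $Y^\circ(L)$ exactly when
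$$\{t^{\xi_j},t^{\eta_j}\}\in NK_2(L)\qquad(j\ge1).\tag{4}$$
By 2.2(a) and the Steinberg relation, the given point $t\in(K^*)^r$ lifts to some $y\in Y^\circ(K)$.

**Step 2: the class.** We show that $(\mathsf t^{\xi_0},\mathsf t^{\eta_0})\in H^2(\overline{\mathbb Q}(Y))$ is unramified. Let $v$ be the valuation of a prime divisor, with uniformizer $\varpi$, residue field $k(v)$ and tame symbol $\partial$. Let $\bar t_i$ be the residue of $\mathsf t_i\varpi^{-v(\mathsf t_i)}$. By (4), $\partial\{\mathsf t^{\xi_j},\mathsf t^{\eta_j}\}=w_j^N$ for some $w_j$, for each $j\geq1$.

Let $\Xi\subset k(v)^*/\overline{\mathbb Q}^*$ be the free abelian group generated by the $\bar t_i$ and $w_j$. For $\chi:\Xi\to\mathbb Z$ define $\theta(e_i)=(v(\mathsf t_i),\chi(\bar t_i))$. Then
$$\theta\xi\wedge\theta\eta=\pm\chi(\partial\{\mathsf t^\xi,\mathsf t^\eta\}).$$
By 2.2(b) with $O=\mathbb Z_{(p)}$, every $\chi$ takes $\partial\{\mathsf t^{\xi_0},\mathsf t^{\eta_0}\}$ into $n\mathbb Z$. So this element is an $n$-th power.

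By purity the symbol lies in $\mathrm{Br}(Y)[n]$. Let $B\in H^2(Y)$ be any lift. Then $y^*B=(f,g)$.

**Step 3: smallness.** Let $y'\in Y(L)$. Since $Y$ is smooth, $y'$ extends to an $L[[\tau]]$-point with generic point in $Y^\circ$. The Puiseux field $\bigcup_m L((\tau^{1/m}))$ has the same absolute Galois group as $L$, and the same multiplicative group modulo $N$-th powers. Hence $y'^*B=(t^{\xi_0},t^{\eta_0})$ for some $t\in(L^*)^r$ satisfying (4).

Choose a finitely generated, hence free, submodule $M'\subset M_O$ that contains the $\operatorname{dlog}t_i$ and satisfies
$$\operatorname{dlog}t^{\xi_j}\wedge\operatorname{dlog}t^{\eta_j}\in N\textstyle\bigwedge^2M'\qquad(j\ge1).$$
Apply 2.2(b) to each pair of coordinates of $M'$. We get $\operatorname{dlog}t^{\xi_0}\wedge\operatorname{dlog}t^{\eta_0}\in n\bigwedge^2M'$. So $B$ is small.

**Step 4: the stratification.** Let $\mathcal G\subset\prod_j GL(V_j)$ be the preimage of $\mu_N^r$. It is a central extension of $\mu_N^r$ by the torus of scalars. Put $V=\bigoplus V_j$ and $V^\circ=\prod(V_j\setminus0)$, so that $Y_0=V^\circ/\mathcal G$. Stabilizers of points of $V^\circ$ inject into $\mu_N^r$. Only finitely many stabilizers occur, because $\mathcal G$ has finitely many elements of order dividing $N$.

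Fix a stabilizer $A$. It meets the commutator subgroup trivially, so its normalizer $C$ equals its centralizer. Write $V=V^A\oplus V'$, with $V'=\bigoplus_{\chi\ne1}V'_\chi$ the sum of the other eigenspaces. Let $U\subset V^A\cap V^\circ$ be the open set where the stabilizer equals $A$. As $A$ runs over conjugacy classes, the varieties $U/C$ stratify $Y_0$.

The map $(U\times V')/C\to Y_0$ is étale along $U/C$, because $C$ contains the stabilizers there. Let $\mathcal R\to V'/A$ be the functorial resolution, with fibre $\mathcal R_0$ over $0$. The variety $U\times(V'/A)$ is smooth over $V'/A$ and is a $C/A$-torsor over $(U\times V')/C$. By functoriality, the preimage of $U/C$ in $Y$ is
$$(U\times\mathcal R_0)/(C/A).$$

The group $\mathcal L=\prod_\chi GL(V'_\chi)$ acts on $\mathcal R$, and $C$ acts through $\mathcal L$. A maximal torus of $\mathcal L$ has a dense orbit, so $\mathcal R$ is toric and there are finitely many $\mathcal L$-orbits. We now describe them.

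Let $S_\chi\subset P_\chi\subset GL(V'_\chi)$ be the stabilizers of a nonzero vector and of its line. The fixed locus of $\prod S_\chi$ in $\mathcal R$ is closed and stable under the parabolic subgroup $\prod P_\chi$. The union of its $\mathcal L$-translates is therefore closed. This union contains the dense orbit, so it is all of $\mathcal R$. Thus every orbit has a point whose stabilizer $\mathcal L'$ contains $\prod S_\chi$.

Let $I$ be the set of $\chi$ for which $\mathcal L'$ projects into $P_\chi$. For $\chi\notin I$, the group $\mathcal L'$ contains the stabilizers in $GL(V'_\chi)$ of two independent vectors. These generate $GL(V'_\chi)$, as elementary and diagonal matrices show. So the orbit is
$$\Bigl(\prod_{\chi\in I}(V'_\chi\setminus0)\Bigr)/D$$
for a closed subgroup $D\subset\mathbb G_m^I$ of scalars.

Since $A$ acts trivially on $\mathcal R$, it maps into $D$. Embed $A$ antidiagonally in $C\times D$. The stratum of $Y$ defined by our orbit is the quotient of $U\times\prod_{\chi\in I}(V'_\chi\setminus0)$ by the free action of $(C\times D)/A$. This is a linear quotient. ∎

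## 4. A $p$-adic vanishing theorem

**Lemma 4.1.** *Let $L\supset\overline{\mathbb Q}$ be a henselian valued field of rank one with $|p|<1$. Let $O\subset\bar O$ be the valuation rings of $L$ and $\bar L$. There is an $O$-linear map*
$$\textstyle\bigwedge^2M_O\to H^2(L,\bar O/n),\qquad\operatorname{dlog}x\wedge\operatorname{dlog}y\mapsto p^4(x,y).$$

*Proof.* The argument is a form of the Faltings extension. Put $O_0=O\cap\overline{\mathbb Q}$ and $\varpi=\zeta_p-1$. We use two results.

* (Fontaine [F].) There is an isomorphism $\Omega_{O_0/\mathbb Z}\cong\overline{\mathbb Q}/\varpi^{-1}O_0$ sending $\operatorname{dlog}\zeta_{p^m}$ to $p^{-m}$.
* (Gabber–Ramero [GR, §6.5, especially Theorem 6.5.20].) For an extension of valuation rings $O_0\subset R$ with $\operatorname{Frac}O_0$ algebraically closed, the cotangent complex is concentrated in degree zero and $\Omega_{R/O_0}$ is torsion-free.

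Hence, for $R=O$ or $\bar O$, the torsion submodule of $\Omega_{R/\mathbb Z}$ is the divisible module $R\otimes_{O_0}\Omega_{O_0/\mathbb Z}$. In particular $\Omega_{\bar O/\mathbb Z}[n]\cong\bar O/n$ as a Galois module, with $\operatorname{dlog}\zeta_n\mapsto\varpi$.

Suppose $\sum c_i\operatorname{dlog}x_i=0$ in $\Omega_{L/\mathbb Q}$, with $c_i\in O$. Multiplying by powers of $p$, we may assume $x_i,p/x_i\in O$. The element $\sum c_i(p/x_i)\,dx_i\in\Omega_{O/\mathbb Z}$ is torsion, so it equals $n\omega'$ for some $\omega'\in\Omega_{O/\mathbb Z}$. Choose $y_i$ with $y_i^n=x_i$, and put
$$\omega=\sum c_i(p/y_i)\,dy_i-\omega'\in\Omega_{\bar O/\mathbb Z}.$$
Then $n\omega=0$, and for $\sigma\in\operatorname{Gal}(\bar L/L)$,
$$\sigma\omega-\omega=p\sum c_i\operatorname{dlog}(\sigma y_i/y_i).$$
So $p\varpi\sum c_i(x_i)=0$ in $H^1(L,\bar O/n)$.

Since $\varpi$ divides $p$, the rule $\operatorname{dlog}x\mapsto p^2(x)$ defines a linear map on $M_O$. The cup product of this map with itself is alternating, because $(x,y)=-(y,x)$ and $(x,x)=(x,-1)=0$. ∎

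**Proposition 4.2.** *Fix any embedding $\overline{\mathbb Q}\subset\mathbb C_p$. Let $W$ be a projective $\mathbb C_p$-scheme of dimension at most $8$, and let $B_1,\dots,B_6\in H^2(W)$ be small. Then*
$$p^{30}\,B_1\cup B_2\cup B_3\cup\beta B_4\cup\beta B_5\cup\beta B_6=0\quad\text{in }H^{15}(W).$$

*Proof.* Let $W^{\rm an}$ be the Berkovich space of $W$, with underlying topological space $|W|$. Let $\pi:W^{\rm an}_{\text{ét}}\to|W|$ be the projection of sites. We use the following facts from [Be, 1.2.18, §§2.3–2.4, 4.2.4].

* The space $|W|$ has cohomological dimension at most $\dim W$.
* The residue field $L_x$ of each local ring $\mathcal O_x$ is a henselian valued field.
* For an étale sheaf $\mathcal F$, we have $(R^q\pi_*\mathcal F)_x=H^q(L_x,\mathcal F_{\bar x})$.

On either site, let $\mathfrak m\subset\mathcal O$ be the sheaf of functions of absolute value less than $1$ at every point. The geometric stalk of $\mathfrak m/n$ is $\bar{\mathfrak m}/n$, where $\bar{\mathfrak m}$ is the maximal ideal of the valuation ring of $\bar L_x$. Put $\mathcal A=R\pi_*(\mathfrak m/n)$, and let $\iota:\mathbb Z/n\to\mathfrak m/n$ send $1$ to $p^5$.

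**Claim.** *If $B$ is small, then $\iota B$ and $\iota\beta B$ lift to $H^*(|W|,\tau_{\le1}\mathcal A)$.*

On $|W|$, consider the sheaf $\Omega^2_{\mathcal O/\mathbb Q}$ of abstract Kähler forms. Let $\mathcal M$ be the subsheaf generated additively by the forms $c\operatorname{dlog}u\wedge\operatorname{dlog}u'$, with $c\in\mathfrak m$ and $u,u'\in\mathcal O^*$. It is torsion-free.

For $m$ a power of $p$ we have $K_2^M(\mathcal O)/m\cong R^2\pi_*(\mathbb Z/m)$. Indeed, at a stalk both sides are $K_2(L_x)/m$, since units with residue $1$ are $m$-th powers. So $p\operatorname{dlog}$ defines maps
$$\lambda_m:R^2\pi_*(\mathbb Z/m)\to\mathcal M/m.$$
There is also a map
$$\rho:\mathcal M/n\to R^2\pi_*(\mathfrak m/n),\qquad c\operatorname{dlog}u\wedge\operatorname{dlog}u'\mapsto p^4c\,(u,u').$$
To see that $\rho$ is well defined, take a relation at a stalk and pass to $L_x$. Factor out a coefficient of largest absolute value and apply Lemma 4.1. The composite $\rho\lambda_n$ is the map induced by $\iota$.

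Next we show that $\lambda_n(B)=0$. Let $I$ be the maximal ideal of $\mathcal O_x$. The kernel of $\Omega^2_{\mathcal O_x/\mathbb Q}\to\Omega^2_{L_x/\mathbb Q}$ is generated additively by the forms $h\operatorname{dlog}u\wedge\operatorname{dlog}u'$ and $dh\wedge\operatorname{dlog}u$, with $h\in I$. These lie in $\mathcal M_x$, because $dh=(p+h)\operatorname{dlog}(p+h)$. The kernel is a $\mathbb Q$-vector space, so it lies in $n\mathcal M_x$. Thus vanishing in $\mathcal M_x/n$ can be tested over $L_x$, where it follows from smallness.

Represent the Bockstein triangle by a short exact sequence of complexes $0\to\mathcal C_n\to\mathcal C_{n^2}\to\mathcal C_n\to0$, where $\mathcal C_m$ represents $R\pi_*(\mathbb Z/m)$. The map $R^2\pi_*(\mathbb Z/n^2)\to R^2\pi_*(\mathbb Z/n)$ is onto, so the sequence stays exact after applying $\tau_{\le2}$. The maps $\lambda_m$ send the truncated sequence to
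$$0\to(\mathcal M/n)[-2]\xrightarrow{\,n\,}(\mathcal M/n^2)[-2]\to(\mathcal M/n)[-2]\to0.$$
Regard $B$ as a class in $H^2(|W|,\tau_{\le2}\mathcal C_n)$. Its boundary $B^\sharp\in H^3(|W|,\tau_{\le2}\mathcal C_n)$ lifts $\beta B$. The image of $B^\sharp$ in $H^1(|W|,\mathcal M/n)$ is the boundary of $\lambda_n(B)=0$.

Applying $\rho$, we see that the classes $\iota B$ and $\iota B^\sharp$ in $H^*(|W|,\tau_{\le2}\mathcal A)$ map to zero in the cohomology of $R^2\pi_*(\mathfrak m/n)[-2]$. This proves the Claim.

By the Claim, the product of our six classes, each mapped by $\iota$, comes from
$$H^{15}\bigl(|W|,(\tau_{\le1}\mathcal A)^{\otimes^L6}\bigr).$$
This group vanishes, since $15>8+6$.

Pull back to the adic space $W^{\rm ad}$ [H, §8.3], and map $\mathfrak m/n$ to $\mathcal O^+/n$. It follows that the class in the statement vanishes in $H^{15}(W^{\rm ad}_{\text{ét}},\mathcal O^+/n)$.

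The primitive comparison theorem holds for all proper rigid spaces [Sz, Theorem 3.17]. Together with [H, 3.7.2] and dévissage from $p$ to $n$, it says that
$$H^{15}(W,\mathbb Z/n)\otimes_{\mathbb Z_p}\mathcal O_{\mathbb C_p}\to H^{15}(W^{\rm ad}_{\text{ét}},\mathcal O^+/n)$$
has kernel and cokernel killed by the maximal ideal of $\mathcal O_{\mathbb C_p}$. The source is a finite sum of modules $\mathcal O_{\mathbb C_p}/p^a$, so it has no nonzero element killed by that ideal. The map is therefore injective, and the proposition follows. ∎

## 5. An elliptic curve and a threefold

**Lemma 5.1.** *Over the ring of integers of some number field there is an isogeny of elliptic curves $\mathcal E'\to\mathcal E$ whose kernel is the constant group scheme $\mathbb Z/n$, and whose geometric generic fibres have no complex multiplication.*

*Proof.* For an isogeny $\alpha:E'\to E'/C$ of degree $p$, put
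$$u(E',C)=\Delta(E',\alpha^*\omega)/\Delta(E'/C,\omega),$$
where $\omega$ is an invariant differential and $\Delta$ is the discriminant. This is a modular unit on $X_0(p)$, defined over $\mathbb Q$, with a zero at one cusp and a pole at the other. So we can choose $(E',C)$ over $\overline{\mathbb Q}$ such that $u$ is a root of $x^5-x-1$. This polynomial has Galois group $S_5$. CM points of $X_0(p)$ are defined over solvable extensions of $\mathbb Q$, so $E'$ has no CM.

The number $u$ is an algebraic unit. Suppose $E'$ were a Tate curve with parameter $q$ at a finite place $v$. Then $v(u)$ would be $-12v(p)-(p-1)v(q)$ or $(1-1/p)v(q)$, according as $C=\mu_p$ or not. Both are nonzero, so $E'$ has potentially good reduction everywhere.

At a place of good reduction, $v(u)=-12v(c)$, where $\alpha^*$ acts on Néron differentials by $c$. Hence $\alpha$ is étale everywhere, and a generator of $C$ has nonzero reduction at every place. Choose a point $Q$ of order $n$ with $C\subset\langle Q\rangle$. It has order $n$ modulo every place. Over a large enough number field, take $\mathcal E=\mathcal E'/\langle Q\rangle$. ∎

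Let $a\in H^1(\mathcal E)$ be the class of this torsor, and let $E=\mathcal E_{\overline{\mathbb Q}}$. The class $a$ has order $n$ on $E$. Choose $\sigma\in H^1(E)$ with $\int_Ea\cup\sigma=1$. Let $f,e\in\overline{\mathbb Q}(E)^*$ have Kummer classes $a$ and $\sigma$.

**Lemma 5.2.** *In any field $K\supset\overline{\mathbb Q}(E)$, the element $f$ is étale and $e$ is flat.*

*Proof.* A valuation ring $R$ of $K$ contains all algebraic integers, so properness gives a map $\operatorname{Spec}R\to\mathcal E$. By the Weil pairing, $\sigma$ extends to an fppf $\mu_n$-torsor on $\mathcal E$ over the algebraic integers, namely a pushout of $[n]:\mathcal E\to\mathcal E$. Since $H^1_{\rm fppf}(R,\mu_n)=R^*/R^{*n}$, the element $e$ is flat.

The torsor $a$ gives a finite étale $\mathbb Z/n$-extension $R\to R'$. Its pushout along $\mathbb Z/n\to\mu_n$ is given by a unit $u\in R^*$ with $f\in uK^{*n}$, and it is trivial over $R'$. So $u=y^n$ with $y\in R'$. Then $du\in n\Omega_{R'/\mathbb Z}=n(R'\otimes_R\Omega_{R/\mathbb Z})$, and faithful flatness gives $du\in n\Omega_{R/\mathbb Z}$. ∎

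**Proposition 5.3.** *There are a linearly stratified smooth projective variety $Y$, small classes $B,B'\in H^2(Y)$, a smooth projective threefold $X$, and morphisms $E\xleftarrow{q}X\xrightarrow{\psi}Y$ over $\overline{\mathbb Q}$ such that*
$$q_*\psi^*(B'\cup\beta B)=\pm a.$$

*Proof.* Let $\delta$ be a primitive sixth root of unity, so that $\delta$ and $1-\delta$ are algebraic units. Let $\tilde E\to E$ be the étale cover $y^n=e$. Let $D$ be the smooth projective curve
$$w^n=t(t-1)/(t-\delta).$$
Let $S=(\tilde E\times D)/\mu_n$, where $\mu_n$ multiplies $y$ and $w$ by the same scalar. The action is free, so $S$ is a smooth projective surface. It maps to $E$ and to the $t$-line. The function $h=w/y$ on $S$ satisfies
$$t(t-1)/(t-\delta)=e\,h^n.\tag{5}$$

The functions $t$ and $t-1$ are flat in every extension of $\overline{\mathbb Q}(S)$. Indeed, for any valuation $v$, equation (5) shows that $v(t)+v(t-1)-v(t-\delta)$ is divisible by $n$. The three valuations in this sum are either all equal, or at most one is nonzero. In both cases each is divisible by $n$.

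For $x=0,1,\infty$, the fibre of $t$ over $x$ is $nF_x$, with $F_x\cong E$. So $s=(t)$ and $s'=(t/(t-1))$ are classes in $H^1(S)$, and $\beta s=\pm[F_0-F_\infty]$. We have $s'|_{F_\infty}=0$. By (5),
$$t/(t-1)=eh^n(t-\delta)/(t-1)^2,$$
so $s'|_{F_0}=\sigma$. Therefore
$$\int_Sa\cup s'\cup\beta s=\pm1.\tag{6}$$

On $E\times S$, let $a_1$ and $a_2$ be the pullbacks of $a$ from the first factor and through $S\to E$. Put $b=a_1\cup s$ and $b'=a_2\cup s'$. Since $\beta a=0$ on $E$, equation (6) shows that $b'\cup\beta b$ pushes forward to $\pm a$ on the first factor.

At the generic point, each of $b,b'$ is the symbol of an étale element and a flat element. Apply Proposition 3.2 to both, and let $Y$ be the product of the two resulting varieties, with classes $B,B'$. Resolve the rational map $E\times S\dashrightarrow Y$ to obtain $\psi:X\to Y$. Let $q$ be the map to the first factor.

The classes $\psi^*B-b$ and $d=\psi^*B'-b'$ vanish at the generic point. So they are divisor classes, and $\beta$ kills them. Hence
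$$q_*\psi^*(B'\cup\beta B)=q_*(b'\cup\beta b)+\beta q_*(d\cup b)=\pm a,$$
because $q_*(d\cup b)\in H^0(E)$ has zero Bockstein. ∎

## 6. Cycles on $E^3$

Let $Z$ be smooth and projective over a field $F$. For a $d$-cycle $z$ on $Z$ and a class $c\in H^{2d+1}(Z)$, let
$$\langle z,c\rangle\in H^1(F)$$
be the pushforward of $\operatorname{cl}(z)\cup c$ to $\operatorname{Spec}F$. This pairing commutes with field extension and satisfies the projection formula.

**Proposition 6.1.** *Let $F\supset\mu_n$ be any number field over which $\mathcal E$ and $a$ are defined. There are a prime $\ell$, an embedding $F\subset\mathbb Q_\ell$, and a $1$-cycle $z$ on $E^3_{\mathbb Q_\ell}$ such that $\langle z,a\times a\times a\rangle$ has order $n$.*

As in Nori's work on the Ceresa cycle [N], the cycle will be the image of a genus three curve under an isogeny from its Jacobian.

*Proof.* **Step 1: the prime.** Enlarge $F$ so that $E[n]$ is rational. By Serre's open image theorem [Se], the image of Galois on $H^1(E,\mathbb Z_p)$ contains $1+p^j\operatorname{End}H^1(E,\mathbb Z_p)$ for some $j\geq1$. Choose an endomorphism $M$ of $H^1(E,\mathbb Z_p)$ such that $a$ and $Ma$ are independent modulo $p$.

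By Chebotarev's theorem there is a degree one unramified prime of $F$, over some $\ell\nmid6p$, whose geometric Frobenius acts as $1+p^jM$ modulo $p^{j+1}$. This gives $F\subset\mathbb Q_\ell$. Let $E_0$ be the reduction of $\mathcal E$ over $\mathbb F_\ell$. Then
$$\epsilon=(\mathrm{Fr}-1)/p^j$$
is an endomorphism of $E_0$. The classes $a$ and $\epsilon^*a$ are geometrically independent modulo $p$.

For a symmetric integer $3\times3$ matrix $Q$, put $h_Q=1+\epsilon Q\in\operatorname{End}(E_0^3)$. Let $Q_0=e_{13}+e_{31}$ and
$$\gamma=h_{Q_0}^*(a\times a\times a)\in H^3(E_0^3).$$
Since $a$ is the class of an isogeny, its pullback is additive in homomorphisms. So every $Q\equiv Q_0\pmod n$ gives the same class $\gamma$.

**Step 2: a stable curve.** For $P\in E_0(\mathbb F_\ell)\setminus\{0\}$, consider the stable genus three curve
$$C_P=(E_0\times0\times0)\cup(0\times E_0\times0)\cup(0\times P\times E_0)\subset E_0^3.$$
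Let $\nu\in H^1(E_0)$ be the integral of $\gamma|_{0\times E_0\times E_0}$ along the last factor. Then $\langle C_P,\gamma\rangle-P^*\nu$ is independent of $P$.

We have
$$\gamma|_{0\times E_0\times E_0}=\mathrm{pr}_3^*\epsilon^*a\cup\mathrm{pr}_2^*a\cup\mathrm{pr}_3^*a.$$
So $\nu$ is geometrically a unit multiple of $a$. Thus $\nu-0^*\nu$ is the class of an isogeny onto $E_0$ with kernel $\mathbb Z/n$. By Lang's theorem, $P\mapsto P^*\nu-0^*\nu$ is a surjective homomorphism
$$E_0(\mathbb F_\ell)\to H^1(\mathbb F_\ell)=\mathbb Z/n.$$
Its fibres have at least $n$ elements, since $E_0[n]$ is rational. We can therefore fix $P\neq0$ such that $\langle C_P,\gamma\rangle$ has order $n$.

It remains to lift $C_P$, together with some $h_Q$ with $Q\equiv Q_0\pmod n$, to $\mathbb Z_\ell$.

**Step 3: lifting the homomorphisms.** Choose a basis $\omega,\eta$ of $H^1_{\rm dR}(\mathcal E/\mathbb Z_\ell)=H^1_{\rm crys}(E_0)$, with $\omega$ spanning the Hodge filtration. By Grothendieck–Messing theory [M], principally polarized lifts of $E_0^3$ to $\mathbb Z_\ell$ correspond to Lagrangian lifts of the Hodge filtration. A homomorphism lifts exactly when it respects the filtrations.

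Lagrangian lifts are graphs of symmetric matrices. So the set $\mathfrak A$ of polarized lifts is identified with $\ell\operatorname{Sym}_3(\mathbb Z_\ell)$, with $\mathcal E^3$ at the origin. This identification is a homeomorphism, since it holds modulo each power of $\ell$.

Write $\epsilon^*\omega=c\,\omega+c'\eta$. Then $c'\in\ell\mathbb Z_\ell$. Also $c'\ne0$, since $\epsilon\notin\mathbb Z$ and $E$ has no CM. For $Q\equiv0\pmod\ell$, the map $h_Q^*$ carries the Hodge filtration of $\mathcal E^3$ to the graph of the symmetric matrix
$$c'Q(1+cQ)^{-1}.$$
This matrix defines a lift $\mathcal J_Q\in\mathfrak A$, and $h_Q$ lifts to a homomorphism $\mathcal J_Q\to\mathcal E^3$.

The map $Q\mapsto Q(1+cQ)^{-1}$ is a homeomorphism of $\ell\operatorname{Sym}_3(\mathbb Z_\ell)$. By the Chinese remainder theorem, the $\mathcal J_Q$ with $Q\equiv Q_0\pmod n$ are therefore dense in the open neighbourhood $\mathfrak B=c'\ell\operatorname{Sym}_3(\mathbb Z_\ell)$ of the origin.

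**Step 4: lifting the curve.** The lifts of $C_P$ to $\mathbb Z_\ell$ form a polydisc $\mathfrak D\cong(\ell\mathbb Z_\ell)^6$ [DM]. Since $C_P$ is of compact type, taking Jacobians gives a map $\mathfrak t:\mathfrak D\to\mathfrak A$ defined by power series. Gluing three copies of $\mathcal E$, using a lift of $P$, gives a point of $\mathfrak D$ with Jacobian $\mathcal E^3$. So $\mathfrak t^{-1}(\mathfrak B)$ is open and nonempty.

At a smooth nonhyperelliptic curve of genus three in characteristic zero, the differential of the Torelli map is an isomorphism, by Max Noether's theorem. The determinant of $d\mathfrak t$ is thus a nonzero power series. Hence $\mathfrak t^{-1}(\mathfrak B)$ contains a nonempty open set on which $\mathfrak t$ is an open map and the generic fibres are smooth. By Step 3, there is a lift $\mathcal C$ of $C_P$ with smooth generic fibre $C$ and with Jacobian $\mathcal J_Q$, where $Q\equiv Q_0\pmod n$.

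A section through the smooth locus of $\mathcal C$ gives an Abel–Jacobi map on $C$. By the Néron property it extends over the smooth locus of $\mathcal C$. It extends everywhere on a regular model $\mathcal C'$ obtained by blowing up above the nodes. The new components are rational, so they are contracted. Each elliptic component maps to $E_0^3$ by a translate of its coordinate inclusion. The special fibre thus maps onto a translate of $C_P$. After translating by a section of $\mathcal J_Q$, it maps onto $C_P$ itself.

Let $z$ be the pushforward of $[C]$ under $\mathcal C'\to\mathcal J_Q\to\mathcal E^3$. The trace map for the proper flat curve $\mathcal C'/\mathbb Z_\ell$ commutes with base change. Hence $\langle z,a\times a\times a\rangle$ is the image of $\langle C_P,\gamma\rangle$ under the injection
$$H^1(\mathbb F_\ell)=H^1(\mathbb Z_\ell)\hookrightarrow H^1(\mathbb Q_\ell).$$
It therefore has order $n$. ∎

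## 7. Proof of the Theorem and the Corollary

**Lemma 7.1.** *Let $Z$ be smooth and projective over a field $F$ of characteristic zero, and let $c\in H^{2d+1}(Z)$. Suppose $c$ restricts to zero on every closed subscheme of $Z_{\bar F}$ of dimension at most $d+1$. If a $d$-cycle $z$ on $Z$ vanishes in $CH_d(Z_{\bar F})/n$, then $\langle z,c\rangle=0$.*

*Proof.* There is a closed subscheme $W\subset Z$ of dimension at most $d+1$, defined over $F$ and containing the support of $z$, such that $z=0$ in $CH_d(W_{\bar F})/n$. Both $\operatorname{cl}(z)\in H^*_W(Z)$ and $c|_W\in H^*(W)$ vanish over $\bar F$. So both lie in the first step of the Hochschild–Serre filtration, and their product in $H^*_W(Z)$ lies in the second step. Pushforward to $\operatorname{Spec}F$ preserves the filtration, and the second step of $H^1(F)$ is zero. ∎

*Proof of the Theorem.* Take the data of Proposition 5.3. Put $u=B'\cup\beta B$ and
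$$Z=Y^3,\qquad c=p^{30}\,u\times u\times u\in H^{15}(Z).$$
We show that $CH_7(Z)/n$ is infinite over $\overline{\mathbb Q}$.

Suppose it is generated by finitely many cycles $z_1,\dots,z_m$. Choose a number field $F$ over which all our varieties, morphisms and cycles are defined, and descend $u$ to $Y_F$. After enlarging $F$, we may assume that $q_*\psi^*u=\pm a$ holds over $F$, and that $\langle z_i,c\rangle=0$ for all $i$.

Apply Proposition 6.1 to $F$, obtaining $F\subset\mathbb Q_\ell$ and a cycle $z$. Put
$$z'=(\psi^3)_*(q^3)^*z\in CH_7(Z_{\mathbb Q_\ell}).$$
By the projection formula, and since $n=p^{31}$,
$$\langle z',c\rangle=\pm p^{30}\langle z,a\times a\times a\rangle\neq0.\tag{7}$$

Extend the embedding of $F$ to $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. By rigidity, $z'-\sum m_iz_i$ vanishes in $CH_7(Z_{\overline{\mathbb Q}_\ell})/n$ for some integers $m_i$. The fields $\overline{\mathbb Q}_\ell$ and $\mathbb C_p$ are abstractly isomorphic, and Proposition 4.2 holds for every embedding $\overline{\mathbb Q}\subset\mathbb C_p$. So $c$ vanishes on every closed subscheme of $Z_{\overline{\mathbb Q}_\ell}$ of dimension at most $8$. Lemma 7.1 now gives
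$$\langle z',c\rangle=\sum m_i\langle z_i,c\rangle=0,$$
contradicting (7).

Thus $CH_7(Z)/n$ is infinite, and so is $CH_7(Z)/p$. Since $Z$ is linearly stratified, Lemma 3.1 gives a finite $p$-group $G_0$ of class at most two and an integer $i_0$ with $CH^{i_0}(BG_0)/p$ infinite over $\overline{\mathbb Q}$. The class is exactly two, because finite abelian groups have finitely generated Chow rings.

Put $G=G_0\times\mathbb Z/p$. Then $CH^*(BG)/p=(CH^*(BG_0)/p)[x]$ with $x$ of degree one [T2, Lemma 2.12]. So $CH^i(BG)/p$ is infinite for every $i\ge i_0$. By rigidity the same holds over every algebraically closed field of characteristic zero. ∎

*Proof of the Corollary.* (1) A noetherian graded ring with $\mathbb Z$ in degree zero is a finitely generated abelian group in each degree.

(2) We have $CH^*(GL_m/G)=CH^*BG/(c_1,\dots,c_m)$ [T1, §14]. If this ring were finitely generated in each degree, induction on the degree would give the same for $CH^*BG$.

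(3) For $i>0$ the group $H^{2i}(BG,\mathbb Z)$ is finite, which gives the first assertion. The group $CH^iBG$ is killed by $|G|$, so by rigidity it equals the corresponding group over $\overline{\mathbb Q}$. For large $i$ it is therefore countably infinite. On the other hand, $(MU^*BG\otimes_{MU^*}\mathbb Z)^{2i}$ is the inverse limit of the corresponding groups for the finite skeleta of $BG$ [T1, §2]. These groups are finite for skeleta of dimension greater than $2i$. A profinite group is never countably infinite. ∎
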